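\documentclass[oneside,a4paper,12pt,centertags]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ca}{\mathbf{1}}
\newcommand{\tn}[1]{\|#1\|_{\mathcal{S}_1}}
\newcommand{\hs}[1]{\|#1\|_{\mathcal{S}_2}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\numberwithin{equation}{section}

\begin{document}
\title[Eigenvalues in Short Intervals]{Eigenvalues in Short Intervals and\\ Applications to Multiplicity Bounds}
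\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $k$th eigenvalue of the Laplacian on a closed $n$-manifold of nonnegative sectional curvature has multiplicity at most $Ck^{1-1/(5n)}$, where $C$ depends only on $n$. No assumption is made on the volume or the injectivity radius, and the bounds previously available in this generality were linear in~$k$. The result follows from two-sided estimates for the number of eigenvalues in an interval $(\lambda,(1+\epsilon)\lambda]$ that hold under arbitrary collapse and have the optimal dependence on $\epsilon$. These estimates also give an asymptotically sharp bound for ratios of eigenvalues, and they extend to the Neumann problem on convex domains. A sublinear bound is obtained under nonnegative Ricci curvature as well, for the eigenvalues that exceed the inverse square of the injectivity radius. This answers the first of two questions of Hassannezhad, Kokarev and Polterovich on the growth of multiplicities.
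\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}\label{sec:intro}

The $k$th eigenvalue of the Laplacian on the round $n$-sphere has multiplicity comparable to $k^{1-1/n}$. The remainder estimate in Weyl's law, due to Avakumovi\'c, Levitan and H\"ormander (see~\cite{Ho}), gives an upper bound of the same order on every closed Riemannian manifold, with a constant that depends on the metric. Some dependence is unavoidable, since Colin de Verdi\`ere~\cite{CdV} showed that any finite part of the spectrum can be prescribed when $n\geq3$. We are interested in bounds that use nothing more than a lower bound on the curvature.

Let $M$ be a smooth, closed, connected Riemannian manifold of dimension $n\geq2$ and diameter $D$. The eigenvalues of $\Delta=-\Div\nabla$ are denoted by $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$, the multiplicity of $\lambda_k$ is $m_k$, and $N(\lambda)=\#\{j\geq0:\lambda_j\leq\lambda\}$. For $\Lambda\geq0$, we consider the scale-invariant conditions
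\begin{gather}
\sec\geq-\Lambda^2/D^2,\tag{S$_\Lambda$}\label{S}\\
\Ric\geq-(n-1)\Lambda^2/D^2.\tag{R$_\Lambda$}\label{R}
\end{gather}
The first implies the second. Under \eqref{R}, Gromov~\cite[Appendix~C]{Gr} and Cheng~\cite{Ch} proved that
\begin{equation}\label{eq:GC}
C^{-1}k^{2/n}\leq D^2\lambda_k\leq Ck^2\qquad\forall k\geq1,
\end{equation}
where $C=C(n,\Lambda)$. Gromov's comparison of $N(\lambda)$ with the packing number of $M$ at the scale $\lambda^{-1/2}$ also yields $m_k\leq C(n,\Lambda)k$. Related bounds on doubling spaces are due to Lee and Makarychev~\cite{LM}. On surfaces, the bounds obtained from nodal sets are again linear in $k$ (see~\cite{Na} and the recent sharp result for the two-sphere in~\cite{CLZ}).

Hassannezhad, Kokarev and Polterovich~\cite[Corollary~1.4.1]{HKP} showed that when $\Ric\geq-(n-1)\kappa$ with $\kappa\geq0$, it holds that
\begin{equation}\label{eq:HKP}
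m_k\leq C(n)\big(k+\vol(M)(\kappa^{n/2}+\inj(M)^{-n})\big)\qquad\forall k\geq1,
\end{equation}
where $\inj(M)$ is the injectivity radius. They pointed out that such arguments really count all of the eigenvalues up to $\lambda_k$. In \cite[Open Problem~2]{HKP}, they asked whether the linear growth in $k$ is the best possible, and whether it can be replaced by $k^{1-1/n}$.

A natural approach is to control the remainder in Weyl's law. A remainder with explicit dependence on two-sided curvature bounds and the injectivity radius is given in~\cite{CPR}, and Weyl laws on a fixed singular space are studied in~\cite{AHT,ZZ,DHPW}. Manifolds satisfying \eqref{S} can be much thinner than the wavelength $\lambda^{-1/2}$, however, and then $N(\lambda)$ is not even comparable to the Weyl term. Our main result is a power saving that survives this collapse.

\begin{Thm}\label{Thm:mult}
Suppose that $M$ satisfies \eqref{S}. If $\gamma\in(0,1/4)$, then there exists $C=C(n,\Lambda,\gamma)$ such that
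\[
m_k\leq Ck^{1-\gamma/n}\qquad\forall k\geq1.
\]
In particular, if $M$ has nonnegative sectional curvature, then $m_k\leq C(n)k^{1-1/(5n)}$.
\end{Thm}

To our knowledge, a uniform bound $m_k=o(k)$ was not known even for convex surfaces. The sphere shows that the theorem fails for $\gamma>1$, so the saving in the exponent is optimal up to a factor that does not depend on $n$. We do not reach the exponent $1-1/n$, and we leave the range $1/4\leq\gamma\leq1$ undecided.

Theorem~\ref{Thm:mult} is the limiting case $\epsilon\to0$ of the following estimate for short intervals.

\begin{Thm}\label{Thm:window}
Suppose that $M$ satisfies \eqref{S}. If $\gamma\in(0,1/4)$, then there exists $C=C(n,\Lambda,\gamma)$ such that
\begin{equation}\label{eq:window}
\sqrt{1+\epsilon}-\frac{C}{(D\sqrt\lambda)^{\gamma}}
\leq\frac{N((1+\epsilon)\lambda)}{N(\lambda)}
\leq1+C\sqrt\epsilon+\frac{C}{(D\sqrt\lambda)^{\gamma}}
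\end{equation}
for all $\lambda>0$ and $\epsilon\in[0,1]$.
\end{Thm}

The dependence on $\epsilon$ is optimal on both sides. Indeed, let $M=(\R/L\Z)\times F$, where $F$ is a flat torus with $\lambda_1(F)=1$. As $L\to\infty$, the quotient $N(\lambda)/L$ converges to $\pi^{-1}\sum_{j\geq0}(\lambda-\lambda_j(F))_+^{1/2}$. The limit of the ratio in \eqref{eq:window} is therefore equal to $\sqrt{1+\epsilon}$ when $\lambda=1/2$, and it is at least $1+\sqrt\epsilon$ when $\lambda=1$.

The theorem can be restated as a pair of inequalities between eigenvalues.

\begin{Cor}\label{Cor:ratio}
Suppose that $M$ satisfies \eqref{S}. If $\gamma\in(0,1/4)$, then there exists $C=C(n,\Lambda,\gamma)$ such that
\begin{equation}\label{eq:ratio}
\frac{\lambda_l}{\lambda_k}\leq\big(1+Ck^{-\gamma/n}\big)\frac{l^2}{k^2}\qquad\forall l\geq k\geq1.
\end{equation}
Moreover, if $Ck^{1-\gamma/n}\leq j\leq k$, then $\lambda_{k+j}/\lambda_k\geq1+C^{-1}(j/k)^2$.
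\end{Cor}

Thin flat tori show that the leading constant $1$ in \eqref{eq:ratio} is sharp. Liu~\cite{Liu} proved $\lambda_l\leq Cl^2\lambda_1$ with an absolute constant when $\Ric\geq0$, and universal inequalities for the Neumann eigenvalues of convex domains were obtained by Funano~\cite{Fu}. Spectral asymptotics along collapsing sequences of convex domains were studied by Frank and Larson~\cite{FL}. We show in Corollary~\ref{Cor:convex} that all three results above hold for the Neumann problem on convex domains.

Sectional curvature is only needed to handle the regions where $M$ is thinner than a wavelength. When there are no such regions, the same method applies to Ricci curvature.

\begin{Thm}\label{Thm:Ricci}
Suppose that $M$ has nonnegative Ricci curvature. If $\gamma\in(0,1/8)$, then there exists $C=C(n,\gamma)$ such that $m_k\leq Ck^{1-\gamma/n}$ whenever $\lambda_k>\inj(M)^{-2}$. Moreover,
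\[
m_k\leq C\big(k^{1-\gamma/n}+\vol(M)\inj(M)^{-n}\big)\qquad\forall k\geq1.
\]
\end{Thm}

The linear growth in \eqref{eq:HKP} is thus not the best possible when $\kappa=0$. When $\kappa>0$ and $n\geq3$, classical examples show that it is (see Remark~\ref{Rem:Heis}).

The proofs are guided by the model $\R\times F$. There, the momentum $p$ in the first variable commutes with $\Delta$, and multiplication by $e^{i\xi x}$ changes the energy by $2\xi p+\xi^2$. A state whose energy is within $h^2$ of $1$ can therefore stay in that interval only for a set of $\xi$ of measure $O(h)$. On the other hand, if $P$ is a spectral projection whose rank is a large fraction of $N(1)$, then the finite propagation speed of the wave equation forces the kernel of $P$ to carry a definite mass near the diagonal, and multiplication by $e^{i\xi x}$ hardly disturbs that part of the kernel. Comparing these two facts bounds the rank of~$P$.

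On $M$, we replace the coordinate $x$ by a distance function. The errors are trace class operators, and their norms are controlled by the integral of the Hessian with respect to a measure $\nu$ that gives comparable mass to all balls whose radius is one wavelength. Under collapse, $\nu$ can be very different from any multiple of the Riemannian measure, so the Hessian cannot simply be integrated by parts. We estimate it instead by a packing argument based on Toponogov's theorem.

Section~\ref{sec:prelim} collects the heat kernel estimates that we need. In Section~\ref{sec:abstract}, we introduce a hypothesis \eqref{H}, which asserts the existence of an almost linear function, and we derive both estimates for short intervals from it. The hypothesis is verified under \eqref{S} in Section~\ref{sec:sec}, where Theorems~\ref{Thm:mult} and~\ref{Thm:window} and their corollaries are deduced. Theorem~\ref{Thm:Ricci} is proved in Section~\ref{sec:Ricci}. Three commutator estimates used in Section~\ref{sec:abstract} are postponed to Section~\ref{sec:app}.

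\section{Notation and Preliminaries}\label{sec:prelim}

All of the main statements are invariant under rescaling the metric, so we will work at the energy $\lambda=1$. In this section, and in Sections~\ref{sec:abstract} and~\ref{sec:app}, we assume that $M$ satisfies \eqref{R} and that $D\geq1$. The notation $x\lesssim y$ stands for $x\leq Cy$ with $C$ depending only on $n$ and $\Lambda$, and on $\gamma$ where it occurs. If also $y\lesssim x$, then we write $x\eqsim y$.

Let $d$ be the geodesic distance, let $V(x,r)$ be the volume of the open ball $B(x,r)$, and set $V(x)=V(x,1)$. The Bishop--Gromov inequality gives
\begin{equation}\label{eq:doubling}
V(x,tr)\lesssim t^nV(x,r)\quad\text{and}\quad V(x)\lesssim(1+d(x,y))^nV(y)
\end{equation}
for all $x,y\in M$, $r>0$ and $t\geq1$. Define the measure
\[
d\nu(x)=\frac{dx}{V(x)},
\]
where $dx$ is the Riemannian measure. For each fixed $r>0$, it follows from \eqref{eq:doubling} that $\nu(B(x,r))$ lies between two positive constants depending only on $n$, $\Lambda$ and $r$.

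The heat kernel $p_t$ satisfies the Gaussian estimates (see~\cite{LY,Da})
\begin{equation}\label{eq:Gauss}
p_t(x,y)+\sqrt t\,|\nabla_xp_t(x,y)|+\sqrt t\,|\nabla_yp_t(x,y)|\lesssim\frac{e^{-c\,d(x,y)^2/t}}{V(x,\sqrt t)}\qquad\forall t\in(0,1],
\end{equation}
for some $c=c(n,\Lambda)>0$. The next lemma is a standard form of Gromov's comparison.

\begin{Lem}\label{Lem:count}
It holds that $N(1)\eqsim\nu(M)$, and $N(\lambda)\lesssim\lambda^{n/2}\nu(M)$ for all $\lambda\geq1$.
\end{Lem}

\begin{proof}
For $\lambda\geq1$, we have $N(\lambda)\leq e\int_Mp_{1/\lambda}(x,x)\,dx\lesssim\lambda^{n/2}\nu(M)$ by \eqref{eq:Gauss} and \eqref{eq:doubling}. Now let $x_1,\dots,x_J$ be a maximal set of points with mutual distances at least $2r$. The functions $(r-d(x_j,\cdot))_+$ are nonzero on disjoint sets, and their Rayleigh quotients are at most $4r^{-2}V(x_j,r)/V(x_j,r/2)$. This is at most $1$ for a suitable $r=r(n,\Lambda)$, so $J\leq N(1)$. The balls $B(x_j,2r)$ cover $M$, hence $\nu(M)\lesssim J$.
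\end{proof}

For a continuous function or vector field $u$, set $\|u\|_*=\sup_{x}V(x)^{1/2}|u(x)|$. Integrating \eqref{eq:Gauss} with the help of \eqref{eq:doubling} shows that
\begin{align}
\|e^{-\Delta}u\|_*+\|\nabla e^{-\Delta}u\|_*&\lesssim\|u\|_2,\label{eq:heat1}\\
\|e^{-t\Delta}u\|_*+\|\nabla e^{-t\Delta}u\|_*+\|e^{-t\Delta}\Div Z\|_*&\lesssim t^{-1/2}(\|u\|_*+\|Z\|_*)\label{eq:heat2}
\end{align}
for all $t\in(0,1]$, all smooth functions $u$ and all smooth vector fields $Z$.

The operator norm, the trace norm and the Hilbert--Schmidt norm on complex $L^2$ spaces are denoted by $\|\cdot\|$, $\tn{\cdot}$ and $\hs{\cdot}$. If $S$ is a finite rank operator on $L^2(M)$ whose values are continuous functions or vector fields, then we define
\[
\|S\|_*=\sup\{\|Su\|_*:\|u\|_2\leq1\}.
\]
Note that $\|SR\|_*\leq\|S\|_*\|R\|$ for every bounded operator $R$ on $L^2(M)$. The measure $\nu$ enters our estimates through the following lemma.

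\begin{Lem}\label{Lem:trace}
Suppose that $S$ and $T$ are finite rank operators as above, both scalar-valued or both vector-valued. If $w$ is, respectively, a bounded function or a bounded field of endomorphisms of $TM$, then
\[
\tn{T^*wS}\leq n\|S\|_*\|T\|_*\int_M|w|\,d\nu.
\]
\end{Lem}

\begin{proof}
Let $(e_j)_j$ be an orthonormal basis of $L^2(M)$. Each component of $u\mapsto Su(x)$ is a linear functional of norm at most $\|S\|_*V(x)^{-1/2}$, so $\sum_j|Se_j(x)|^2\leq n\|S\|_*^2/V(x)$. It follows that $\hs{|w|^{1/2}S}^2\leq n\|S\|_*^2\int|w|\,d\nu$, and likewise for $T$. It remains to write $T^*wS=(|w|^{1/2}T)^*w_0(|w|^{1/2}S)$ with $|w_0|\leq1$.
\end{proof}

Finally, for $q\in M$, set $r_q=d(q,\cdot)$ and $b_q=(1+r_q^2)^{1/2}$. The function $b_q$ is $1$-Lipschitz, and $1-|\nabla b_q|^2=b_q^{-2}$ almost everywhere.

\begin{Lem}\label{Lem:base}
There exists $q\in M$ such that $\int_Mb_q^{-1}\,d\nu\lesssim D^{-1}\log(2D)\,\nu(M)$.
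\end{Lem}

\begin{proof}
Let $\sigma:[0,D]\to M$ be a minimising geodesic of unit speed. For $x\in M$ and $r>0$, the set $\{t:d(\sigma(t),x)\leq r\}$ has diameter at most $2r$. Therefore $\int_0^Db_{\sigma(t)}(x)^{-1}\,dt\lesssim\log(2D)$. We integrate in $x$ with respect to $\nu$ and choose $q=\sigma(t)$ for a suitable $t$.
\end{proof}

\section{Manifolds with an Almost Linear Function}\label{sec:abstract}

Consider the following hypothesis on $M$, in which $\delta>0$.
\begin{equation}\tag{H$_\delta$}\label{H}
\begin{minipage}[c]{0.85\textwidth}
There exists a real-valued $f\in C^\infty(M)$ such that $|\nabla f|\leq1$ and
\[
\int_M\big(|\Hess f|+1-|\nabla f|^2\big)\,d\nu\leq\delta\,\nu(M).
\]
\end{minipage}
\end{equation}
This is a global $L^1(\nu)$ version of the almost splitting condition of Cheeger and Colding~\cite{CC1}.

Given such an $f$, set $\partial u=\langle\nabla f,\nabla u\rangle$ and $a=\Delta f$. Then $|a|\lesssim|\Hess f|$, and the formal adjoint of $\partial$ is $\partial^*=a-\partial$. The role of twice the momentum is played by the symmetric operator
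\[
A=i[\Delta,f]=-i(2\partial-a)=-i(\partial-\partial^*).
\]
We truncate it by setting
\[
\Pi_0=\ca_{[0,4]}(\Delta),\qquad\Pi=\ca_{[0,5]}(\Delta),\qquad B=\Pi A\Pi,\qquad W=(I-\Pi)\partial\Pi_0.
\]
We have $\|\partial\Pi\|\leq\sqrt5$, so $B$ is self-adjoint with $\|B\|\leq2\sqrt5$. Since $\Pi=e^{-\Delta}(e^{\Delta}\Pi)$, it follows from \eqref{eq:heat1} that
\begin{equation}\label{eq:Pi}
\|\Pi\|_*+\|\nabla\Pi\|_*\lesssim1.
\end{equation}
The momentum is almost conserved, in the sense that
\begin{equation}\label{eq:comm}
\tn{[\Delta,B]}+\hs{W}^2+\hs{(I+\Delta)^{-1/2}a\Pi_0}^2\lesssim\delta\,\nu(M).
\end{equation}
This is proved in Lemma~\ref{Lem:comm}.

\subsection{The Upper Estimate}
Let $U_\xi$ denote multiplication by $e^{i\xi f}$ for $\xi\in\R$. Such phases are a familiar tool for locating essential spectrum (see, for instance,~\cite{CL}). Here we compute the average of $\hs{PU_\xi P}^2$ in two ways, where $P$ is a spectral projection.

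The first computation uses the functional calculus of Cheeger, Gromov and Taylor~\cite{CGT} (see also \cite[Section~4]{AMM}). If $\eta$ is an even Schwartz function and $\widehat\eta$ is supported in $[-1,1]$, then $\eta(\sqrt\Delta)=\frac1{2\pi}\int_{-1}^1\widehat\eta(t)\cos(t\sqrt\Delta)\,dt$. By finite propagation speed, the kernel of $\eta(\sqrt\Delta)$ vanishes where $d(x,y)>1$.

\begin{Lem}\label{Lem:below}
Suppose that \eqref{H} holds. If $J\subseteq[0,2]$ is an interval and $P=\ca_J(\Delta)$ has rank $m$, then
\[
m^2\lesssim\nu(M)\int_{-1}^1\hs{PU_\xi P}^2\,d\xi.
\]
\end{Lem}

\begin{proof}
The kernel $P(x,y)$ is real and symmetric, so
\[
\hs{PU_\xi P}^2=\Tr(PU_\xi^*PU_\xi)=\iint P(x,y)^2e^{i\xi(f(x)-f(y))}\,dx\,dy.
\]
The function $\int_{-1}^1(1-|\xi|)e^{i\xi t}\,d\xi=2(1-\cos t)/t^2$ is nonnegative, and it is at least $1/2$ when $|t|\leq1$. Since $f$ is $1$-Lipschitz, we obtain
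\begin{equation}\label{eq:Fejer}
\iint_{d(x,y)\leq1}P(x,y)^2\,dx\,dy\leq2\int_{-1}^1\hs{PU_\xi P}^2\,d\xi.
\end{equation}

Now fix an even function $\varphi\geq0$ in $C_c^\infty((-1/2,1/2))$ with $\int\varphi=2$, and define $\eta(s)=\int\varphi(t)\cos(st)\,dt$. Then $\eta\geq2\cos1\geq1$ on $[0,2]$, and the kernel $K$ of $\eta(\sqrt\Delta)$ vanishes where $d(x,y)>1$. The rapid decay of $\eta$ and Lemma~\ref{Lem:count} give $\iint K^2=\sum_j\eta(\sqrt{\lambda_j})^2\lesssim\nu(M)$. We also have
\[
m\leq\Tr\big(P\eta(\sqrt\Delta)\big)=\iint_{d(x,y)\leq1}P(x,y)K(x,y)\,dx\,dy,
\]
so the result follows from the Cauchy--Schwarz inequality and \eqref{eq:Fejer}.
\end{proof}

The second computation uses \eqref{eq:comm} and the shortness of the interval.

\begin{Lem}\label{Lem:above}
Suppose that \eqref{H} holds. If $h\in(0,1]$ and $P=\ca_{[1-h^2,1+h^2]}(\Delta)$ has rank~$m$, then
\[
\int_{-1}^1\hs{PU_\xi P}^2\,d\xi\lesssim hm+\frac{\log(2/h)}{h^2}\,\delta\,\nu(M).
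\]
\end{Lem}

\begin{proof}
The range $|\xi|\leq h$ contributes at most $2hm$, so suppose that $h\leq|\xi|\leq1$. Write $U=U_\xi$ and $H=\Delta-I$, and note that $\|PH\|\leq h^2$. Let $G=G_\xi$ be the inverse of $B+\xi+ih$ on the range of $\Pi$, extended by zero to the orthogonal complement. Then $\|G\|\leq1/h$, and the spectral theorem for $B$ shows that
\begin{equation}\label{eq:average}
\int_\R\hs{G_\xi P}^2\,d\xi=\frac{\pi m}{h}.
\end{equation}

We will use three identities. The product rule gives
\begin{equation}\label{eq:boost}
HU-UH=\xi U(A+\xi|\nabla f|^2)
\end{equation}
on smooth functions. Since $H$ commutes with $\Pi$ and with $P$, we have
\begin{equation}\label{eq:HG}
HGP=GPH-G[\Delta,B]GP.
\end{equation}
Finally, the operator $R=(I-\Pi)\partial(\Pi-\Pi_0)H^{-1}$, where $H$ is inverted on the range of $\Pi-\Pi_0$, satisfies $\|R\|\leq1$ and $(I-\Pi)\partial G=WG+RHG$. Therefore
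\begin{equation}\label{eq:BG}
BG=AG+2iWG+2iRHG-i(I-\Pi)aG.
\end{equation}

Starting from $PUP=PU(B+\xi+ih)GP$, we substitute \eqref{eq:BG}, then \eqref{eq:boost}, and then \eqref{eq:HG}. The result is $PUP=E_1+E_2$, where
\begin{align*}
E_1&=PU(\xi^{-1}-2iR)G[\Delta,B]GP+\xi PU(1-|\nabla f|^2)GP-iPU(I-\Pi)aGP,\\
E_2&=\xi^{-1}PHUGP-PU(\xi^{-1}-2iR)GPH+ihPUGP+2iPUWGP.
\end{align*}

The first term of $E_1$ is estimated by \eqref{eq:comm}. Lemma~\ref{Lem:trace} and \eqref{H} apply to the other two terms, because \eqref{eq:Pi} implies that
\[
\|U^*P\|_*+\|(I-\Pi)U^*P\|_*\lesssim1\quad\text{and}\quad\|GP\|_*=\|\Pi GP\|_*\lesssim1/h.
\]
For $E_2$, we use $h^2/|\xi|\leq h$ in the first two terms and \eqref{eq:comm} in the last. Altogether,
\[
\tn{E_1}\lesssim\frac{\delta\,\nu(M)}{|\xi|h^2}\quad\text{and}\quad\hs{E_2}^2\lesssim h^2\hs{GP}^2+\frac{\delta\,\nu(M)}{h^2}.
\]
Since $\|PUP\|\leq1$, we have $\hs{PUP}^2\leq\tn{E_1}+\hs{PUP}\hs{E_2}$, and hence
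\[
\hs{PUP}^2\leq2\tn{E_1}+\hs{E_2}^2.
\]
We conclude by integrating over $h\leq|\xi|\leq1$ and applying \eqref{eq:average}.
\end{proof}

\begin{Prop}\label{Prop:upper}
Suppose that \eqref{H} holds. If $h\in(0,1]$, then
\[
\frac{N(1+h^2)-N(1)}{N(1)}\lesssim h+\frac{\sqrt{\delta\log(2/h)}}{h}.
\]
\end{Prop}

\begin{proof}
Let $m$ be as in Lemma~\ref{Lem:above} and set $\theta=m/\nu(M)$. Lemmas~\ref{Lem:below} and~\ref{Lem:above} give $\theta^2\lesssim h\theta+h^{-2}\delta\log(2/h)$, so $\theta\lesssim h+h^{-1}\sqrt{\delta\log(2/h)}$. The result follows because $N(1+h^2)-N(1)\leq m$ and $\nu(M)\eqsim N(1)$.
\end{proof}

\subsection{The Lower Estimate}
We start from the Thomas--Reiche--Kuhn sum rule, which Harrell and Stubbe~\cite{HS} used to derive universal eigenvalue inequalities. The estimate \eqref{eq:comm} allows us to apply it with a cutoff that is almost sharp.

\begin{Prop}\label{Prop:lower}
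Suppose that \eqref{H} holds. There exists $C=C(n,\Lambda)$ such that
\[
\frac{N(1+\epsilon)}{N(1)}\geq\sqrt{1+\epsilon}-C\delta^{1/3}\qquad\forall\epsilon\in[0,1].
\]
\end{Prop}

\begin{proof}
Set $\tau=\delta^{1/3}$. We may assume that $\tau\leq\epsilon$, since the left side is at least $1$. Choose a smooth nonincreasing function $F$ that equals $1$ on $[0,1]$, vanishes on $[1+\tau,\infty)$, and satisfies $|F^{(j)}|\lesssim\tau^{-j}$ for $j\leq3$. For $u\in[1,2]$, let $F_u(s)=F(s/u)$, which vanishes for $s\geq4$, and define $\Phi(u)=\sum_jF_u(\lambda_j)$. We claim that
\begin{equation}\label{eq:ODE}
\Phi(u)\leq2u\Phi'(u)+C\tau\,\nu(M)\qquad\forall u\in[1,2].
\end{equation}
The claim says that $(u^{-1/2}\Phi(u))'\geq-C\tau\,\nu(M)$. Taking $u=(1+\epsilon)/(1+\tau)$, we then have
\[
N(1+\epsilon)\geq\Phi(u)\geq\sqrt u\,\big(\Phi(1)-C\tau\,\nu(M)\big)\geq\sqrt u\,\big(N(1)-C\tau\,\nu(M)\big),
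\]
and the proposition follows from Lemma~\ref{Lem:count}.

It remains to establish \eqref{eq:ODE}. Let $(\phi_j)_j$ be a real orthonormal basis of eigenfunctions and write $A_{kj}=\langle A\phi_j,\phi_k\rangle=i(\lambda_k-\lambda_j)\langle f\phi_j,\phi_k\rangle$. Integration by parts gives the sum rule
\[
\int_M|\nabla f|^2\phi_j^2\,dx=\langle(\Delta-\lambda_j)(f\phi_j),f\phi_j\rangle=\sum_{k:\,\lambda_k\neq\lambda_j}\frac{|A_{kj}|^2}{\lambda_k-\lambda_j}.
\]
We multiply by $F_u(\lambda_j)$ and sum over $j$. By Lemma~\ref{Lem:trace} and \eqref{eq:Pi}, the left side differs from $\Phi(u)$ by at most $\tn{\Pi(1-|\nabla f|^2)\Pi}\lesssim\delta\,\nu(M)$. If $\lambda_j\leq4$ and $\lambda_k>5$, then $\lambda_k-\lambda_j\geq(1+\lambda_k)/6$, so by \eqref{eq:comm} these terms contribute at most
\[
6\hs{(I+\Delta)^{-1/2}(I-\Pi)A\Pi_0}^2\lesssim\hs{W}^2+\hs{(I+\Delta)^{-1/2}a\Pi_0}^2\lesssim\delta\,\nu(M).
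\]
The remaining terms only involve the matrix entries $B_{kj}$ of $B$. After symmetrising them in $j$ and $k$, we obtain
\begin{equation}\label{eq:sym}
\Phi(u)\leq\frac12\sum_{j,k}Q(\lambda_j,\lambda_k)|B_{kj}|^2+C\delta\,\nu(M),
\end{equation}
where $Q(s,t)=-\int_0^1F_u'(s+\theta(t-s))\,d\theta\geq0$.

The error estimate for the trapezoidal rule shows that
\[
\Big|Q(s,t)+\frac{F_u'(s)+F_u'(t)}{2}\Big|\lesssim\frac1\tau\min\Big\{1,\frac{(s-t)^2}{\tau^2}\Big\}\lesssim\int_0^{1/\tau}|e^{iv(t-s)}-1|^2\,dv.
\]
For $v>0$, we also have
\[
\sum_{j,k}|e^{iv(\lambda_k-\lambda_j)}-1|^2|B_{kj}|^2=\hs{e^{iv\Delta}Be^{-iv\Delta}-B}^2\leq2\|B\|\,v\,\tn{[\Delta,B]}\lesssim v\,\delta\,\nu(M).
\]
Therefore, \eqref{eq:sym} implies that
\begin{equation}\label{eq:diag}
\Phi(u)\leq-\frac12\sum_jF_u'(\lambda_j)\|B\phi_j\|_2^2+C\tau^{-2}\delta\,\nu(M).
\end{equation}

Finally, let $B_0=-2i\Pi\partial\Pi$. Lemma~\ref{Lem:trace} gives $\tn{B-B_0}=\tn{\Pi a\Pi}\lesssim\delta\,\nu(M)$, and since $B$ and $B_0$ have norm at most $2\sqrt5$, also $\tn{B^*B-B_0^*B_0}\lesssim\delta\,\nu(M)$. We may thus replace $B$ by $B_0$ in \eqref{eq:diag} at a cost of $C\tau^{-1}\delta\,\nu(M)$. Now $\|B_0\phi_j\|_2^2\leq4\lambda_j$, whilst $-\sum_j\lambda_jF_u'(\lambda_j)=u\Phi'(u)$ and $\tau^{-2}\delta=\tau$. This proves \eqref{eq:ODE}.
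\end{proof}

\section{Manifolds with Sectional Curvature Bounded Below}\label{sec:sec}

We now verify \eqref{H} when $M$ satisfies \eqref{S} and $D\geq1$. Set $\alpha=\Lambda\coth\Lambda$, with $\alpha=1$ when $\Lambda=0$. Two standard consequences of \eqref{S} will be used (see, for instance,~\cite{Pe,BBI}).

First, if $c_1,c_2:[0,1]\to M$ are minimising geodesics of constant speed with $c_1(0)=c_2(0)$, then
\begin{equation}\label{eq:Top}
d(c_1(t),c_2(t))\geq t^\alpha d(c_1(1),c_2(1))\qquad\forall t\in(0,1].
\end{equation}
Toponogov's theorem reduces this to the plane of constant curvature $-\Lambda^2/D^2$. There, the dilation $\exp(tv)\mapsto\exp(v)$ is $t^{-\alpha}$-Lipschitz on the convex ball of radius $tD$, because $\sinh(u)/\sinh(tu)\leq t^{-\alpha}$ for $0<u\leq\Lambda$.

Second, the Hessian comparison theorem gives $\Hess r_q\leq\alpha/r_q$ away from $q$, and $\Hess b_q\leq\alpha/b_q$ on $M$. These inequalities hold in the sense of distributions, both on $M$ and along each geodesic. In particular, $\Hess b_q$ is a tensor-valued measure. Since a nonnegative symmetric tensor is bounded by its trace, the total variation measure satisfies
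\begin{equation}\label{eq:Hess}
|\Hess b_q|\leq\Delta b_q+2n\alpha\,b_q^{-1}dx.
\end{equation}

The next lemma shows that, as measured by $\nu$, most points lie close to the interior of a minimising geodesic from $q$.

\begin{Lem}\label{Lem:pack}
Suppose that $q\in M$, $T>0$ and $s\in(0,1/2]$. Let $K=\{r_q\leq T\}$, and for each $y\in K$, choose a minimising geodesic $c_y:[0,1]\to M$ of constant speed from $q$ to $y$. If
\[
E=\{x\in K:d(x,c_y(1-s))\geq2\text{ for all }y\in K\},
\]
then $\nu(E)\lesssim s\,\nu(B(q,T+1))$.
\end{Lem}

\begin{proof}
Call a set $r$-separated when its points have mutual distances at least $r$, and let $p(r)$ be the largest cardinality of an $r$-separated subset of $K$. Set $\beta=(1-s)^\alpha\geq2^{-\alpha}$. Each ball of radius $\beta/2$ has $\nu$-measure bounded below, so $p(\beta)\lesssim\nu(B(q,T+1))$. Since $p$ is nonincreasing, we have
\[
\int_1^2\big(p(\beta r)-p(r)\big)\frac{dr}{r}=\int_\beta^1p(r)\frac{dr}{r}-\int_{2\beta}^2p(r)\frac{dr}{r}\leq p(\beta)\log(1/\beta).
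\]
Hence there exists $r\in[1,2]$ such that $p(\beta r)-p(r)\lesssim s\,\nu(B(q,T+1))$.

Let $Y\subseteq K$ be an $r$-separated set with $p(r)$ points, and let $X$ be a maximal $2$-separated subset of $E$. By \eqref{eq:Top}, the points $c_y(1-s)$ with $y\in Y$ form a $\beta r$-separated subset of $K$ with $p(r)$ points. They have distance at least $2\geq\beta r$ from $X$, so $\#X+p(r)\leq p(\beta r)$. The balls of radius $2$ centred on $X$ cover $E$, and therefore $\nu(E)\lesssim\#X\leq p(\beta r)-p(r)$.
\end{proof}

Near the interior of a long minimising geodesic, the Hessian of $b_q$ is small on average. The proof uses the excess function of Abresch and Gromoll~\cite{AG}, in the manner of~\cite{CC1,CN}.

\begin{Lem}\label{Lem:cell}
For all $q,z\in M$, it holds that $|\Hess b_q|(B(z,3))\lesssim V(z)$. Moreover, if $y\in M$ and $R>0$ satisfy $d(q,z)\geq R$, $d(z,y)\geq R$ and $d(q,y)=d(q,z)+d(z,y)$, then
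\[
|\Hess b_q|(B(z,3))\lesssim V(z)/R.
\]
\end{Lem}

\begin{proof}
By \cite[Theorem~6.33]{CC1}, there is a smooth function $\chi:M\to[0,1]$ that equals $1$ on $B(z,3)$, is supported in $B(z,4)$, and satisfies $|\nabla\chi|+|\Delta\chi|\lesssim1$. The first estimate follows from \eqref{eq:Hess}, since $\int\chi\,d(\Delta b_q)=\int\langle\nabla\chi,\nabla b_q\rangle\,dx\lesssim V(z)$.

For the second estimate, we may now assume that $R\geq8$, so that $r_q,r_y\geq R/2$ on $B(z,4)$. The function $e=r_q+r_y-d(q,y)$ is nonnegative and vanishes at $z$. If $c$ is a unit speed geodesic with $c(0)=z$, then Hessian comparison gives
\[
e(c(t))\leq e(c(t))+e(c(-t))-2e(z)\leq4\alpha t^2/R\qquad\forall t\in[0,4).
\]
Thus $e\lesssim1/R$ on $B(z,4)$. We also have $0\leq b_q-r_q\leq1/R$ and $\Delta r_y\geq-2n\alpha/R$ there. It follows that
\[
\int\chi\,d(\Delta b_q)=\int(e+b_q-r_q)\Delta\chi\,dx-\int\chi\,d(\Delta r_y)\lesssim V(z)/R,
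\]
and another application of \eqref{eq:Hess} finishes the proof.
\end{proof}

\begin{Prop}\label{Prop:sec}
Suppose that $M$ satisfies \eqref{S} and that $D\geq1$. Then \eqref{H} holds for some $\delta\lesssim D^{-1}(\log2D)^2$.
\end{Prop}

\begin{proof}
Choose $q$ as in Lemma~\ref{Lem:base}, write $b=b_q$, and define
\[
\omega(x)=|\Hess b|(B(x,1))/V(x).
\]
Lemma~\ref{Lem:cell} shows that $\omega\lesssim1$.

Fix $T\geq8$ and consider the annulus $\mathcal A_T=\{T/2<r_q\leq T\}$. Let $s\in(0,1/2]$ and let $E$ be the set in Lemma~\ref{Lem:pack}. If $x\in\mathcal A_T\setminus E$, then there is a point $z=c_y(1-s)$ with $d(x,z)<2$. It satisfies $d(q,z)\geq T/4$ and $d(z,y)=s\,d(q,y)\geq sT/4$, so Lemma~\ref{Lem:cell} and \eqref{eq:doubling} give $\omega(x)\leq C_0/(sT)$ with $C_0=C_0(n,\Lambda)$. Taking $s=C_0/(tT)$, we deduce that
\[
\nu(\{x\in\mathcal A_T:\omega(x)>t\})\lesssim\frac{\nu(B(q,2T))}{tT}\qquad\forall t\geq2C_0/T.
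\]
Since $\omega\lesssim1$, integration in $t$ yields $\int_{\mathcal A_T}\omega\,d\nu\lesssim T^{-1}(\log T)\,\nu(B(q,2T))$.

We sum over the powers of two $T\in[8,2D]$, and use $\omega\lesssim b^{-1}$ on $\{r_q\leq4\}$. As $\sum_TT^{-1}\ca_{B(q,2T)}\lesssim b^{-1}$, this gives $\int\omega\,d\nu\lesssim\log(2D)\int b^{-1}d\nu$. Fubini's theorem and \eqref{eq:doubling} show that $\int V^{-1}d|\Hess b|\lesssim\int\omega\,d\nu$. By the choice of $q$, we conclude that
\begin{equation}\label{eq:bq}
\int_M\frac{d|\Hess b|}{V}+\int_M(1-|\nabla b|^2)\,d\nu\lesssim\frac{(\log2D)^2}{D}\,\nu(M).
\end{equation}

It remains to smooth $b$. Fix a partition of unity $(\chi_l)_l$ subordinate to finitely many charts, let $b_{l,t}$ be the mollification of $b$ at scale $t$ in the $l$th chart, and set $f_t=\sum_l\chi_lb_{l,t}$. As $t\to0$, we have $b_{l,t}\to b$ uniformly and in $W^{1,2}$ on the support of~$\chi_l$. The terms containing derivatives of the $\chi_l$ therefore have a sum that tends to zero, uniformly in the case of $\nabla f_t$ and in $L^1$ in the case of $\Hess f_t$. Also, $\Hess b_{l,t}$ differs from the mollification of $\Hess b$ by a term that tends to zero in $L^1$. Since the metric and $V$ are continuous, it follows that $\nabla f_t\to\nabla b$ in $L^2$, that $\limsup_{t\to0}\|\nabla f_t\|_\infty\leq1$, and that
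\[
\limsup_{t\to0}\int_M|\Hess f_t|\,d\nu\leq\int_M\frac{d|\Hess b|}{V}.
\]
In view of \eqref{eq:bq}, the function $f=f_t/\max\{1,\|\nabla f_t\|_\infty\}$ has the required properties when $t$ is small enough.
\end{proof}

\subsection{The Multiplicity Bound for Closed Manifolds}
The results stated under \eqref{S} in the introduction can now be deduced.

\begin{proof}[Proof of Theorem~\ref{Thm:window}]
After rescaling the metric, we may assume that $\lambda=1$. If $D<1$, then $N(2)\lesssim1$ by \eqref{eq:GC}, and \eqref{eq:window} holds once $C$ is large. If $D\geq1$, then Proposition~\ref{Prop:sec} provides \eqref{H} with $\delta\lesssim D^{-1}(\log2D)^2$. The lower bound follows from Proposition~\ref{Prop:lower}, since $\delta^{1/3}\lesssim D^{-\gamma}$. Proposition~\ref{Prop:upper} with $h=\max\{\sqrt\epsilon,D^{-1/4}\}$ gives
\[
\frac{N(1+\epsilon)-N(1)}{N(1)}\lesssim\sqrt\epsilon+D^{-1/4}(\log2D)^{3/2}\lesssim\sqrt\epsilon+D^{-\gamma},
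\]
which is the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:mult}]
Apply \eqref{eq:window} with $(1+\epsilon)\lambda=\lambda_k$. When $\epsilon>0$ is small, we have $m_k=N(\lambda_k)-N(\lambda)$ and $N(\lambda)\leq k$. Letting $\epsilon\to0$ and using \eqref{eq:GC}, we obtain
\[
m_k\lesssim k\,(D\sqrt{\lambda_k})^{-\gamma}\lesssim k^{1-\gamma/n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:ratio}]
For any fixed $k_0=k_0(n,\Lambda,\gamma)$, the case $k\leq k_0$ of \eqref{eq:ratio} follows from \eqref{eq:GC}. We may therefore assume that $k$ is large and that $\lambda_l>\lambda_k$. Apply the lower bound in \eqref{eq:window} successively at $\lambda=\lambda_k,2\lambda_k,4\lambda_k,\dots$. The errors form a geometric series, so by \eqref{eq:GC} we have
\[
N(t\lambda_k)\geq(1-Ck^{-\gamma/n})\sqrt t\,N(\lambda_k)\geq(1-Ck^{-\gamma/n})\sqrt t\,k\qquad\forall t\geq1.
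\]
The left side is at most $l$ when $t<\lambda_l/\lambda_k$, which proves \eqref{eq:ratio}.

For the second statement, we may assume that $\lambda_{k+j}<2\lambda_k$. Apply the upper bound in \eqref{eq:window} with $(1+\epsilon)\lambda=\lambda_{k+j}$ and let $\lambda$ increase to $\lambda_k$. This gives
\[
j/k\lesssim(\lambda_{k+j}/\lambda_k-1)^{1/2}+k^{-\gamma/n},
\]
and the last term can be absorbed when $j\geq Ck^{1-\gamma/n}$ with $C$ large.
\end{proof}

\subsection{The Multiplicity Bound for Convex Domains}
Since the constant in \eqref{eq:window} does not involve the volume, the estimate passes to collapsed limits. We use the theorem of Cheeger and Colding~\cite[Theorem~7.9]{CC2} that, under uniform bounds on the dimension and diameter and a uniform lower bound on the Ricci curvature, each $\lambda_k$ is continuous with respect to measured Gromov--Hausdorff convergence.

\begin{Cor}\label{Cor:convex}
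Suppose that $\Omega\subseteq\R^n$ is a bounded convex domain of diameter $D$. If $\gamma\in(0,1/4)$, then the conclusions of Theorems~\ref{Thm:mult} and~\ref{Thm:window} and Corollary~\ref{Cor:ratio} hold for the Neumann eigenvalues of $\Omega$, with $C=C(n,\gamma)$.
\end{Cor}

\begin{proof}
Let $\Sigma_t\subseteq\R^{n+2}$ be the boundary of the product of $\overline\Omega$ with a closed planar disc of radius $t$. The projection onto $\overline\Omega$ changes intrinsic distances by $O(t)$. It sends the normalised area measure of $\Sigma_t$ to the normalised Lebesgue measure of $\Omega$, up to an error of total variation $O(t)$. Each $\Sigma_t$ is in turn a measured Gromov--Hausdorff limit of smooth convex hypersurfaces (see \cite[Section~10.2]{BBI} for the convergence of the metrics). Hence $\overline\Omega$ is a limit of closed $(n+1)$-manifolds of nonnegative sectional curvature. The Laplacian of this limit is the Neumann Laplacian, since Lipschitz functions are dense in $W^{1,2}(\Omega)$.

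It follows that \eqref{eq:window} holds on $\Omega$ when neither $\lambda$ nor $(1+\epsilon)\lambda$ is an eigenvalue, and then in general because $N$ is right-continuous. The other conclusions were derived from \eqref{eq:window} and \eqref{eq:GC} alone, and \eqref{eq:GC} holds for the Neumann eigenvalues of convex domains in $\R^n$ by \cite[Sections~1.2 and~1.3]{HKP}.
\end{proof}

\section{The Multiplicity Bound for Nonnegative Ricci Curvature}\label{sec:Ricci}

When unit balls have volume bounded below, $\nu$ is comparable to the Riemannian measure, and Bochner's formula can take the place of the packing argument. We use Croke's estimate \cite[Proposition~14]{Cr}, which states that $V(x,r)\geq c(n)r^n$ for $r\leq\inj(M)/2$.

\begin{Prop}\label{Prop:Ric}
Suppose that $\Ric\geq0$ and $\inj(M)\geq1$. Then \eqref{H} holds for some $\delta\lesssim(D^{-1}\log2D)^{1/2}$.
\end{Prop}

\begin{proof}
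We have $D\geq1$ and $V(x)\eqsim1$, so $d\nu\eqsim dx$ and $\|u\|_*\eqsim\|u\|_\infty$. Choose $q$ as in Lemma~\ref{Lem:base}, and write $b=b_q$ and $\beta=D^{-1}\log2D$. Laplacian comparison gives $\Delta b\geq-n/b$ in the sense of distributions. The measure $\Delta b$ has total mass zero, so its total variation is at most $2n\int b^{-1}dx\lesssim\beta\vol(M)$.

Let $f_t=e^{-t\Delta}b$ for $t\in(0,1]$. Then $\|\Delta f_t\|_1\lesssim\beta\vol(M)$. Since $|\nabla b|\leq1$, the gradient bound in \eqref{eq:Gauss} also gives $\|\Delta f_t\|_\infty=\|e^{-t\Delta}\Div\nabla b\|_\infty\lesssim t^{-1/2}$. Therefore
\[
\|\Delta f_t\|_2^2\lesssim t^{-1/2}\beta\vol(M).
\]
Set $f=f_1$. The Bakry--\'Emery estimate~\cite{BE} gives $|\nabla f|^2\leq e^{-\Delta}|\nabla b|^2\leq1$, and
\[
\int_M(1-|\nabla f|^2)\,dx=\int_Mb^{-2}\,dx+2\int_0^1\|\Delta f_t\|_2^2\,dt\lesssim\beta\vol(M).
\]
Bochner's formula shows that $\|\Hess f\|_2\leq\|\Delta f\|_2$, so $\int|\Hess f|\,dx\lesssim\beta^{1/2}\vol(M)$ by the Cauchy--Schwarz inequality. Since $\beta\leq1$, the result follows.
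\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Ricci}]
Suppose that $\lambda\geq\inj(M)^{-2}$, and rescale so that $\lambda=1$. We apply Propositions~\ref{Prop:Ric} and~\ref{Prop:upper} with $h=\max\{\sqrt\epsilon,D^{-1/8}\}$. This proves the upper bound in \eqref{eq:window} for such $\lambda$ and for $\gamma<1/8$. The proof of Theorem~\ref{Thm:mult} then gives $m_k\lesssim k^{1-\gamma/n}$ whenever $\lambda_k>\inj(M)^{-2}$.

If instead $\lambda_k\leq\inj(M)^{-2}$, then we rescale so that $\inj(M)=1$. Lemma~\ref{Lem:count} and Croke's estimate give $m_k\leq N(1)\lesssim\vol(M)$, as required.
\end{proof}

\begin{Rem}\label{Rem:Heis}
When $\kappa>0$ and $n\geq3$, the term $k$ in \eqref{eq:HKP} cannot be replaced by any function that is $o(k)$. Let $M_j$ be the quotient of the Heisenberg group, with the metric $dx^2+dy^2+(dz-x\,dy)^2$, by the lattice $j\Z\times j\Z\times\Z$. Each $M_j$ covers $M_1$ and has volume $j^2$, so the geometric term in \eqref{eq:HKP} is $O(j^2)$. For each $l\in\N$, the number $4\pi^2l^2+2\pi l$ is an eigenvalue of multiplicity at least $lj^2$ (see~\cite{GW}). Its index is at most $C(l)j^2$ by the heat trace bound in Lemma~\ref{Lem:count}, which only uses a lower bound on the Ricci curvature at the unit scale. A version of \eqref{eq:HKP} with $o(k)$ in place of $k$ would therefore bound $l$ by a constant as $j\to\infty$, which is impossible. Products with a fixed flat torus give examples for $n>3$.
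\end{Rem}

\section{Appendix: Commutator Estimates}\label{sec:app}

We keep the notation of Section~\ref{sec:abstract} and prove \eqref{eq:comm}. The starting point is an expression for $[\Delta,\partial]$ in which only two derivatives of $f$ occur, and no curvature.

\begin{Lem}\label{Lem:identity}
On smooth functions, it holds that $[\Delta,\partial]=\nabla^*(2\Hess f+a)\nabla-a\Delta$.
\end{Lem}

\begin{proof}
Let $u$ and $v$ be smooth and real-valued. Since $\partial^*=a-\partial$, we have
\[
\int_M([\Delta,\partial]u)\,v\,dx=\int_M\big(\langle\nabla\partial u,\nabla v\rangle+\langle\nabla u,\nabla\partial v\rangle-a(\Delta u)v\big)\,dx.
\]
The symmetry of the Hessians of $u$ and $v$ gives the pointwise identity
\[
\langle\nabla\partial u,\nabla v\rangle+\langle\nabla u,\nabla\partial v\rangle=2\Hess f(\nabla u,\nabla v)+\partial\langle\nabla u,\nabla v\rangle.
\]
The result follows because $\int\partial w\,dx=\int aw\,dx$ for every smooth function $w$.
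\end{proof}

\begin{Lem}\label{Lem:comm}
Suppose that \eqref{H} holds. Then
\begin{enumerate}
\item $\tn{[\Delta,B]}\lesssim\delta\,\nu(M)$;
\item $\hs{W}^2\lesssim\delta\,\nu(M)$;
\item $\hs{(I+\Delta)^{-1/2}a\Pi_0}^2\lesssim\delta\,\nu(M)$.
\end{enumerate}
\end{Lem}

\begin{proof}
If $S$ and $T$ are finite rank operators with values in $C^\infty(M)$, then Lemmas~\ref{Lem:identity} and~\ref{Lem:trace} show that
\begin{equation}\label{eq:ST}
\tn{T^*[\Delta,\partial]S}\lesssim\big(\|\nabla T\|_*\|\nabla S\|_*+\|T\|_*\|\Delta S\|_*\big)\,\delta\,\nu(M).
\end{equation}

(1) Taking $S=T=\Pi$ in \eqref{eq:ST} and using \eqref{eq:Pi}, we obtain $\tn{[\Delta,\Pi\partial\Pi]}\lesssim\delta\,\nu(M)$. The same bound holds for $[\Delta,\Pi\partial^*\Pi]$ by taking adjoints, and $B=-i\Pi(\partial-\partial^*)\Pi$.

(2) For $t>0$, let $S_t=e^{t\Delta}\Pi_0$ and $T_t=e^{-t\Delta}W$. In a basis of eigenfunctions, we have
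\[
\Tr(T_t^*[\Delta,\partial]S_t)=\sum_{\lambda_j\leq4}\,\sum_{\lambda_k>5}(\lambda_k-\lambda_j)e^{-t(\lambda_k-\lambda_j)}|\langle\partial\phi_j,\phi_k\rangle|^2,
\]
and so
\begin{equation}\label{eq:W}
\hs{W}^2=\int_0^\infty\Tr(T_t^*[\Delta,\partial]S_t)\,dt.
\end{equation}
It follows from \eqref{eq:Pi} that $\|\nabla S_t\|_*+\|\Delta S_t\|_*\lesssim e^{4t}$, and that
\[
\|W\|_*\leq\|\nabla\Pi\|_*+\|\Pi\|_*\|\partial\Pi_0\|\lesssim1.
\]
For $t\leq1$, we then have $\|T_t\|_*+\|\nabla T_t\|_*\lesssim t^{-1/2}$ by \eqref{eq:heat2}. For $t\geq1$, we use \eqref{eq:heat1} to obtain
\[
\|T_t\|_*+\|\nabla T_t\|_*\lesssim\|e^{-(t-1)\Delta}W\|\lesssim e^{-5t}.
\]
We insert these bounds in \eqref{eq:ST} and integrate as in \eqref{eq:W}.

(3) Let $T=(I+\Delta)^{-1}a\Pi_0$. The quantity to be estimated is $\Tr(\Pi_0aT)$, so by Lemma~\ref{Lem:trace} it suffices to prove that $\|T\|_*\lesssim1$. Let $\|u\|_2\leq1$ and $v=\Pi_0u$. Then
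\[
av=\partial v-\Div(v\nabla f),
\]
where $\partial v$ and $v\nabla f$ are bounded in $L^2$, and also in the norm $\|\cdot\|_*$ by \eqref{eq:Pi}. The operator $(I+\Delta)^{-1}\Div$ has norm at most $1$ on $L^2$, hence $\|Tu\|_2\lesssim1$. The spectral theorem gives
\[
Tu=\int_0^1e^{-t}e^{-t\Delta}(av)\,dt+e^{-1}e^{-\Delta}Tu.
\]
We apply \eqref{eq:heat2} to the first term and \eqref{eq:heat1} to the second, and conclude that $\|Tu\|_*\lesssim1$.
\end{proof}

\end{document}
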